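\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\AInn}{\overline{\operatorname{Inn}}}
\newcommand{\id}{\mathrm{id}}
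\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\Ta}{\mathrm{T}_{\mathrm{a}}}
\newcommand{\Tw}{\mathrm{T}_{\mathrm{w}}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\core}{\mathrm{c}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}

\title[Approximately inner modular automorphisms]{Approximately inner modular automorphisms \\ and the structure of type $\III$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bicentralizer was introduced in order to prove that the modular automorphisms of an amenable type $\III_1$ factor are approximately inner. We determine what this property means for an arbitrary von Neumann algebra $M$ with separable predual. It holds if and only if $M$ is generated by an increasing sequence of finite subalgebras with compatible expectations, and if and only if $M$ has an almost periodic state with point spectrum in any prescribed dense subgroup. For a factor $M$, we show that $M \ovt R_\infty \cong N \ovt R_\infty$ for some type $\II_1$ factor $N$ exactly when the modular automorphisms of $M$ are weakly inner. The $R_\infty$-absorbing factors with this property are classified by their continuous core. Both characterizations have a type $\III_\lambda$ counterpart. Finally, we show that Connes' conjecture on approximately inner automorphisms fails even for modular automorphisms.
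\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $M$ be any von Neumann algebra with separable predual, acting in standard form on $\rL^2(M)$. An automorphism $\theta$ of $M$ is \emph{approximately inner} if it lies in the closure $\AInn(M)$ of the inner automorphisms for the $u$-topology. It is \emph{weakly inner} if
$$\Big\| \sum_j \theta(x_j) Jy_jJ \Big\| = \Big\| \sum_j x_j Jy_jJ \Big\|$$
for all finite families $x_j, y_j \in M$, that is, if $\theta \odot \id$ extends to an automorphism of the $\mathrm C^*$-algebra generated by $M$ and $M'$. Given a faithful state $\varphi \in M_*$, put
\begin{align*}
\rT(M) &= \{ t \in \R \mid \sigma_t^\varphi \text{ is inner}\}, \\
\Ta(M) &= \{ t \in \R \mid \sigma_t^\varphi \text{ is approximately inner}\}, \\
\Tw(M) &= \{ t \in \R \mid \sigma_t^\varphi \text{ is weakly inner}\}.
\end{align*}
The subgroups $\rT(M) \subset \Ta(M) \subset \Tw(M)$ do not depend on $\varphi$. The first one is Connes' invariant \cite{Co72} and the other two are closed.

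The uniqueness of the amenable type $\III_1$ factor is proved by way of these groups. For such a factor $M$, amenability gives $\Tw(M) = \R$. Connes \cite{Co85} showed that $\Ta(M) = \R$ implies that $M$ is the Araki--Woods factor $R_\infty$, and he introduced the bicentralizer to pass from $\Tw(M)$ to $\Ta(M)$. Haagerup \cite{Ha85} then proved that the bicentralizer of $M$ is trivial.

The bicentralizer part of this argument is now understood without amenability. Ando, Haagerup, Houdayer and Marrakchi \cite{AHHM18} constructed the bicentralizer flow and showed that a self-bicentralizing type $\III_1$ factor would have $\Ta(M) = \{0\}$. Marrakchi proved that this flow is ergodic \cite{Ma18} and developed the relative theory \cite{Ma23, Ma26}. The bicentralizer problem was recently solved by Houdayer and Marrakchi \cite{HM26}. We refer to \cite{Zh26} for another proof and to \cite{Op26} for the relative conjecture.

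This paper deals with the other part of the argument, namely the structure theorem that the bicentralizer was meant to serve. We describe the meaning of $\Ta(M)$ and $\Tw(M)$ for algebras that need not be amenable. In both descriptions, finite von Neumann algebras take the place that matrix algebras have in the amenable theory.

\subsection*{Filtrations by finite subalgebras}
A \emph{$\varphi$-filtration} of $M$ is an increasing sequence $(M_n)_n$ of unital von Neumann subalgebras that are globally invariant under $\sigma^\varphi$ and whose union generates $M$. By \cite{Ta71}, every $M_n$ is then the range of a $\varphi$-preserving conditional expectation. Given a subgroup $\Gamma \subset \R$, we say that $\varphi$ is \emph{$\Gamma$-almost periodic} if $\log \Delta_\varphi$ is diagonalizable with eigenvalues in $\Gamma$.

\begin{letterthm}\label{thm:filtration}
Let $M$ be any von Neumann algebra with separable predual. The following assertions are equivalent:
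\begin{itemize}
\item[$(\rm i)$] Every modular automorphism of $M$ is approximately inner.
\item[$(\rm ii)$] For some faithful state $\varphi \in M_*$, there is a $\varphi$-filtration of $M$ by finite von Neumann algebras.
\item[$(\rm iii)$] For every dense subgroup $\Gamma \subset \R$, there is a $\Gamma$-almost periodic faithful normal state on $M$.
\end{itemize}
In that case, for every dense subgroup $\Gamma \subset \R$, the $\Gamma$-almost periodic states that satisfy $(\rm ii)$ are norm dense among the faithful normal states.

Moreover, for arbitrary $M$, a real number $T$ belongs to $\Ta(M)$ if and only if there are a faithful state $\varphi \in M_*$ and a $\varphi$-filtration $(M_n)_n$ such that $T \in \rT(M_n)$ for all $n$.
\end{letterthm}

Haagerup's reduction theorem \cite{HJX10} embeds any $M$ with expectation into a larger algebra that has a filtration by finite subalgebras. Theorem \ref{thm:filtration} says exactly when no enlargement is needed. Filtrations by semifinite subalgebras were known to exist for type $\III_0$ factors \cite{Co72} and, through their classification, for amenable factors.

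Almost periodic states are what gives a type $\III_1$ factor a discrete decomposition, and they need not exist \cite{Co74}. Marrakchi \cite{Ma24} showed that a full factor may have none even when its modular group is relatively compact in the outer automorphism group. By $(\rm i) \Rightarrow (\rm iii)$, no such obstruction occurs when the modular group is trivial modulo $\AInn(M)$.

Theorem \ref{thm:filtration} assumes neither factoriality nor the McDuff property, and its proof uses no classification result. We first change the state so that the approximating unitaries all lie in one abelian subalgebra $A$ of the centralizer. We then prove a Weyl--von Neumann type statement: $\log \Delta_\varphi$ is \emph{equal} to $a - JaJ$, for some bounded $a \in A$, on an arbitrarily large part of $\rL^2(M)$.

\subsection*{The type of a factor up to tensoring with $R_\infty$}
For any factor $M$, the factor $M \ovt R_\infty$ is of type $\III_1$. Our second result says how much of the type of $M$ it retains.

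\begin{letterthm}\label{thm:stable}
Let $M$ be any factor with separable predual and $0 < \lambda < 1$.
\begin{itemize}
\item[$(\rm i)$] We have $M \ovt R_\infty \cong N \ovt R_\infty$ for some type $\II_1$ factor $N$ if and only if $\Tw(M) = \R$.
\item[$(\rm ii)$] We have $M \ovt R_\infty \cong N \ovt R_\infty$ for some type $\III_\lambda$ factor $N$ if and only if $\frac{2\pi}{\log \lambda} \in \Tw(M)$.
\end{itemize}
\end{letterthm}

The proof is short, but it rests on deep theorems of Connes \cite{Co75a}, Masuda--Tomatsu \cite{MT12} and Marrakchi \cite{Ma18}, recalled in Section \ref{sec:prelim}. A modular flow acts trivially on centralizing sequences, so the classification theorems do not apply to it directly. The point is that they do apply to $\sigma^\varphi \otimes \sigma^\psi \otimes \id$ on $M \ovt R_\infty \ovt R_\infty$.

Write $\core(M)$ for the continuous core of $M$. We obtain the following classification.

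\begin{lettercor}\label{cor:core}
Let $\mathcal C$ be the class of factors $M$ with separable predual such that $M \cong M \ovt R_\infty$ and $\Tw(M) = \R$. Every $M \in \mathcal C$ satisfies
$$M \cong \core(M) \ovt R_\infty.$$
The map $M \mapsto \core(M)$ is a bijection between the isomorphism classes in $\mathcal C$ and the isomorphism classes of McDuff type $\II_\infty$ factors with separable predual.
\end{lettercor}

Thus, inside $\mathcal C$, the trace-scaling flow carries no information beyond the algebra on which it acts.

\subsection*{Connes' conjecture for modular automorphisms}
In \cite[Section IV]{Co85}, Connes conjectured that weakly inner automorphisms of type $\III_1$ factors are approximately inner (see also the discussion after \cite[Theorem B]{AHHM18}). Marrakchi \cite{Ma18} disproved this. Connes only needed the conjecture for modular automorphisms, where it reads $\Ta(M) = \Tw(M)$, and one could hope to deduce this case from the triviality of the bicentralizer. It fails as badly as possible.

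\begin{letterthm}\label{thm:example}
There is a type $\III_1$ factor $M$ with separable predual such that $\Tw(M) = \R$ and $\Ta(M) = \{0\}$. This factor has no almost periodic faithful normal state, although $M \ovt R_\infty \cong N \ovt R_\infty$ for some type $\II_1$ factor $N$.
\end{letterthm}

\subsection*{Open question}
For $M \in \mathcal C$, Corollary \ref{cor:core} provides a filtration by type $\II_1$ \emph{factors}. The subalgebras built in the proof of Theorem \ref{thm:filtration} have a center in general, and we were not able to remove it.

\begin{question}
Let $M$ be a type $\III_1$ factor with separable predual such that $\Ta(M) = \R$. Does $M$ have a filtration by type $\II_1$ factors?
\end{question}

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

Apart from ultrapowers, all von Neumann algebras have separable predual. All states are normal.

\subsection{Standard form and automorphisms}
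We use the standard form of \cite{Ha73}. We write $x \eta y = xJy^*J\eta$ for $x, y \in M$ and $\eta \in \rL^2(M)$, we denote by $\xi_\varphi$ the positive vector of a state $\varphi$, and we put $\|x\|_\varphi = \|x\xi_\varphi\|$.

The canonical implementation $\theta \mapsto U(\theta)$ identifies the Polish group $\Aut(M)$ with a strongly closed group of unitaries on $\rL^2(M)$. We have $U(\Ad u) = uJuJ$ and $U(\sigma_t^\varphi) = \Delta_\varphi^{\ri t}$. Hence $t \in \Ta(M)$ if and only if $\Delta_\varphi^{\ri t}$ is a strong limit of operators $uJuJ$ with $u \in \mathcal U(M)$.

The weakly inner automorphisms form a subgroup of $\Aut(M)$ that contains the inner ones. It is closed, because the operator norm is strongly lower semicontinuous and inversion is continuous. In particular, it contains $\AInn(M)$.

We use two further standard facts. Firstly, if faithful states $\varphi_n$ converge in norm to a faithful state $\varphi$, then for every $t \in \R$,
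\begin{equation}\label{eq:continuity}
[\mathrm D\varphi_n : \mathrm D\varphi]_t \to 1 \quad \text{and} \quad \Delta_{\varphi_n}^{\ri t} \to \Delta_\varphi^{\ri t} \quad \text{strongly}
\end{equation}
(see \cite[Section IX.1]{Ta03}). Secondly, if a group $G \subset \Aut(M)$ preserves a faithful state $\varphi$, then
\begin{equation}\label{eq:mean}
\overline{M^G \xi_\varphi} = \{ \eta \in \rL^2(M) \mid U(\theta)\eta = \eta \text{ for all } \theta \in G\}.
\end{equation}
Indeed, the projection of $x\xi_\varphi$ on the right hand side is $y \xi_\varphi$, where $y \in M^G$ is the element of least $\|\cdot\|_\varphi$-norm in the weakly closed convex hull of $Gx$.

\subsection{Ultrapowers}
Fix a nonprincipal ultrafilter $\omega$ on $\N$ and let $M^\omega$ be the Ocneanu ultrapower \cite{AH12}. Its standard space sits in the Hilbert space ultrapower $\rL^2(M)^\omega$ and contains $\rL^2(M)$, and the left and right actions are computed termwise. A bounded sequence $(x_n)_n$ represents an element of the centralizer $(M^\omega)_{\varphi^\omega}$ if and only if $\lim_{n \to \omega}\|x_n \varphi - \varphi x_n\| = 0$. A bounded sequence of eigenoperators of $\sigma^\varphi$ with a common eigenvalue always represents an element of $M^\omega$.

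\begin{prop}[{\cite[Proposition 4.1]{AHHM18}}]\label{prop:AHHM}
Let $M$ be a factor and $\theta \in \Aut(M)$. If there is a nonzero partial isometry $v \in M^\omega$ such that $vx = \theta(x)v$ for all $x \in M$, then $\theta$ is weakly inner.
\end{prop}

\subsection{A model for $R_\infty$}\label{subsec:model}
Let $d \in \mathbf M_3(\C)$ be the density matrix proportional to $\operatorname{diag}(1, e^{-1}, e^{-\sqrt 2})$. Put
$$(Q, \psi) = \overline{\bigotimes_{n \geq 1}} \, (\mathbf M_3(\C), \Tr(d \, \cdot \,)) \quad \text{and} \quad \Gamma_0 = \Z + \sqrt 2 \, \Z.$$
Then $Q \cong R_\infty$ by \cite{AW68}. Finite permutations of the tensor factors are implemented by unitaries of $Q_\psi$, so $(Q_\psi)' \cap Q = \C 1$. We also have $\sigma_t^\psi = \lim_n \Ad((d^{\otimes n})^{\ri t}) \in \AInn(Q)$.

For $\gamma \in \Gamma_0$, put $Q(\gamma) = \{ v \in Q \mid \sigma_t^\psi(v) = e^{\ri \gamma t}v \text{ for all } t\}$. The matrix units of the $n$-th tensor factor satisfy $e_{12}^{(n)} \in Q(1)$ and $e_{13}^{(n)} \in Q(\sqrt 2)$. Taking products over distinct tensor factors, we see that $Q(\gamma) \neq \{0\}$ for all $\gamma \in \Gamma_0$. Moreover, $\rL^2(Q) = \bigoplus_{\gamma \in \Gamma_0} \overline{Q(\gamma)\xi_\psi}$.

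\subsection{Results on approximately inner automorphisms}
The results of this subsection are not used in the proof of Theorem \ref{thm:filtration}.

\begin{thm}[Marrakchi \cite{Ma18}]\label{thm:Marrakchi}
Let $M$ be a factor and $\theta \in \Aut(M)$ a weakly inner automorphism. Then $\theta \otimes \id \in \AInn(M \ovt R_\infty)$.
\end{thm}

A bounded sequence $(x_n)_n$ in a factor $P$ is \emph{centralizing} if $\|x_n \rho - \rho x_n\| \to 0$ for all $\rho \in P_*$. An automorphism $\alpha$ is \emph{centrally trivial} if $\alpha(x_n) - x_n \to 0$ $*$-strongly for all such sequences.

A flow $\alpha : \R \curvearrowright P$ has the \emph{Rohlin property} \cite[Definition 4.1]{MT12} if for every $p \in \R$, the $\alpha$-equicontinuous part of the algebra of centralizing sequences contains a unitary $w$ with $\alpha_t(w) = e^{\ri pt}w$ for all $t$. This is the case if for every $p \in \R$, there are a centralizing sequence of unitaries $(w_n)_n$ and real numbers $p_n \to p$ such that
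\begin{equation}\label{eq:Rohlin}
\alpha_t(w_n) = e^{\ri p_n t} w_n \quad \text{for all } t \in \R \text{ and all } n.
\end{equation}

\begin{thm}\label{thm:classification}
Let $P$ be a factor.
\begin{itemize}
\item[$(\rm i)$] \textup{(Connes \cite{Co75a})} Assume that $P$ is McDuff. Let $\alpha, \beta \in \AInn(P)$ be such that no nonzero power of $\alpha$ or of $\beta$ is centrally trivial. Then $\alpha$ and $\beta$ are outer conjugate.
\item[$(\rm ii)$] \textup{(Masuda--Tomatsu \cite[Theorem 5.14]{MT12})} Let $\alpha, \beta$ be flows on $P$ with the Rohlin property such that $\alpha_t \circ \beta_{-t} \in \AInn(P)$ for all $t \in \R$. Then $\alpha$ and $\beta$ are cocycle conjugate.
\end{itemize}
\end{thm}

\section{Filtrations by finite subalgebras}

Throughout this section, $M$ is any von Neumann algebra and $\Lambda \neq \{0\}$ is a closed subgroup of $\R$ contained in $\Ta(M)$.

\subsection{Commuting approximating unitaries}
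For a finite dimensional abelian unital subalgebra $B \subset M$, put $\mathrm P_B(x) = \sum_p pxp$, where $p$ runs over the minimal projections of $B$. If $\varphi$ is a faithful state, then so is $\varphi \circ \mathrm P_B$, and $B$ lies in its centralizer.

\begin{lem}\label{lem:step}
Let $\varphi$ be any faithful state, $A \subset M_\varphi$ any finite dimensional abelian unital subalgebra and $t \in \Ta(M)$. Let $\mathcal F$ be a finite subset of the unit ball of $\rL^2(M)$ and $\varepsilon > 0$. Then there are a finite dimensional abelian subalgebra $B \subset M$ containing $A$ and a unitary $v \in B$ such that
$$\|\varphi \circ \mathrm P_B - \varphi\| \leq \varepsilon \quad \text{and} \quad \|v \eta v^* - \Delta_\varphi^{\ri t}\eta\| \leq \varepsilon \quad \text{for all } \eta \in \mathcal F.$$
\end{lem}

\begin{proof}
Take unitaries $u_n \in M$ with $\Ad(u_n) \to \sigma_t^\varphi$. Since $\sigma_t^\varphi$ preserves $\varphi$ and fixes $A$ pointwise, $u = (u_n)^\omega$ is a unitary of $A' \cap (M^\omega)_{\varphi^\omega}$. Choose a partition of unity $e_1, \dots, e_m$ by spectral projections of $u$ and $z_1, \dots, z_m \in \T$ such that $\|u - \sum_j z_j e_j\| \leq \varepsilon/4$.

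We lift this partition to $A' \cap M$. Let $(b_n)_n$ be a bounded sequence of selfadjoint elements that represents $\sum_j j e_j$. Replacing $b_n$ by $\mathrm P_A(b_n)$, we may assume that $b_n \in A' \cap M$. Partition $\R$ into intervals $I_1, \dots, I_m$ with $j$ in the interior of $I_j$, and put $e_{j, n} = 1_{I_j}(b_n)$. The spectral measure of $b_n$ in the state $\varphi$ concentrates near $\{1, \dots, m\}$ as $n \to \omega$. Therefore $(e_{j, n})_n$ represents $e_j$.

Let $B_n$ be the algebra generated by $A$ and $e_{1, n}, \dots, e_{m, n}$, and put $v_n = \sum_j z_j e_{j, n}$. For every minimal projection $p \in A$, the sequence $(pe_{j, n})_n$ represents an element of $(M^\omega)_{\varphi^\omega}$. Hence $\lim_{n \to \omega}\|\varphi \circ \mathrm P_{B_n} - \varphi\| = 0$. For $\eta \in \mathcal F$, computing in $\rL^2(M^\omega)$ gives
$$\lim_{n \to \omega} \|v_n \eta v_n^* - \Delta_\varphi^{\ri t}\eta\| = \lim_{n \to \omega} \|v_n \eta v_n^* - u_n \eta u_n^*\| \leq \varepsilon/2.$$
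So $B = B_n$ and $v = v_n$ work for $\omega$-almost every $n$.
\end{proof}

The iteration below follows the pattern of \cite[Theorem 3.2]{Po81} and \cite[Theorem 3.1]{Ha85}. The argument for the faithfulness of the limit state is the one in the proof of \cite[Theorem C]{AHHM18}.

\begin{prop}\label{prop:abelian}
Let $\varphi_0$ be any faithful state on $M$ and $\varepsilon > 0$. There are a faithful state $\varphi$ with $\|\varphi - \varphi_0\| \leq \varepsilon$ and an abelian von Neumann subalgebra $A \subset M_\varphi$ such that for every $t \in \Lambda$, the unitary $\Delta_\varphi^{\ri t}$ lies in the strong closure of $\{uJuJ \mid u \in \mathcal U(A)\}$.
\end{prop}

\begin{proof}
Let $(\eta_j)_{j \geq 1}$ be dense in the unit ball of $\rL^2(M)$. Let $(t_n)_{n \geq 1}$ run through a countable dense subset of $\Lambda$, taking each value infinitely often. Put $A_0 = \C 1$. Lemma \ref{lem:step} provides inductively finite dimensional abelian algebras $A_n \supset A_{n - 1}$, faithful states $\varphi_n = \varphi_{n - 1} \circ \mathrm P_{A_n} = \varphi_0 \circ \mathrm P_{A_n}$ and unitaries $v_n \in A_n$ such that
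$$\|\varphi_n - \varphi_{n - 1}\| \leq 2^{-n}\varepsilon \quad \text{and} \quad \|v_n \eta_j v_n^* - \Delta_{\varphi_{n - 1}}^{\ri t_n}\eta_j\| \leq 2^{-n} \quad \text{for } j \leq n.$$

Put $\varphi = \lim_n \varphi_n$ and $A = \bigvee_n A_n$. The state $\varphi$ commutes with every $A_n$, hence so does its support $e$. Thus $\varphi_n(e) = \varphi_0(e)$ for all $n$. Letting $n \to \infty$ gives $\varphi_0(e) = 1$. So $\varphi$ is faithful and $A \subset M_\varphi$.

Let $t$ be a value of the sequence $(t_n)_n$. By \eqref{eq:continuity}, we have $v_nJv_nJ \to \Delta_\varphi^{\ri t}$ strongly along the indices $n$ with $t_n = t$. The conclusion follows for all $t \in \Lambda$ by density.
\end{proof}

\subsection{A Weyl--von Neumann theorem for the modular operator}
Fix $\varphi$ and $A$ as in Proposition \ref{prop:abelian}. The von Neumann algebra generated by $A$, $JAJ$ and $\{\Delta_\varphi^{\ri t} \mid t \in \R\}$ is abelian. We identify it with $\rL^\infty(\Omega, \mu)$ for a probability space $(\Omega, \mu)$. On bounded sets, strong convergence becomes convergence in measure. The operator $H = \log \Delta_\varphi$ becomes a real measurable function on $\Omega$.

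For $a = a^* \in A$, put $\partial a = a - JaJ$, so that
$$e^{\ri t \partial a} = U(\Ad e^{\ri t a}).$$
The map $a \mapsto Ja^*J$ is a normal $*$-homomorphism on $A$, so it commutes with Borel functional calculus.

Put $\Lambda^\perp = \{s \in \R \mid st \in 2\pi\Z \text{ for all } t \in \Lambda\}$ and $|s|_\Lambda = \operatorname{dist}(s, \Lambda^\perp)$. When $\Lambda = \R$, this is the absolute value. We say that a real measurable function $K$ on $\Omega$ is \emph{admissible} if for every $t \in \Lambda$, the function $e^{\ri t K}$ is a limit in measure of functions $uJuJ$ with $u \in \mathcal U(A)$. By Proposition \ref{prop:abelian}, the function $H - \partial a$ is admissible for every $a = a^* \in A$.

The next lemma is the key step. If $K$ is already small, then by using a large $t$, we can make it as small as we like with a correction of small operator norm. Averaging over the position of a spectral cut is a device from \cite{Co75b}.

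\begin{lem}\label{lem:cut}
Let $K$ be admissible, $t \in \Lambda$ with $t > 0$, and $0 < \delta \leq 1/t$. Let $E \subset \Omega$ be a measurable set on which $|K|_\Lambda \leq \delta$. Then for every $\delta' > 0$, there are $b = b^* \in A$ and a measurable set $E' \subset E$ such that
$$\|b\| \leq \pi/t, \qquad \mu(E \setminus E') \leq t\delta, \qquad |K - \partial b|_\Lambda \leq \delta' \ \text{ on } E'.$$
\end{lem}

\begin{proof}
We may assume that $\delta' \leq \delta$. On $E$, choose a measurable function $K_0$ with $|K_0| \leq \delta$ such that $K - K_0$ takes its values in $\Lambda^\perp$. Then $e^{\ri t K} = e^{\ri t K_0}$ on $E$. By admissibility, there are $u \in \mathcal U(A)$, a set $E_1 \subset E$ with $\mu(E \setminus E_1) \leq t\delta/2$ and a real function $r$ with $|r| \leq \delta'$ such that
$$uJuJ = e^{\ri t(K_0 + r)} \quad \text{on } E_1.$$
View $z = u$ and $z' = Ju^*J$ as functions from $\Omega$ to $\T$. On $E_1$, we have $z = e^{\ri \vartheta}z'$, where $\vartheta = t(K_0 + r)$ satisfies $|\vartheta| \leq 2t\delta < \pi$.

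Let $\Arg : \T \to (-\pi, \pi]$ be the principal argument. For $\zeta \in \T$, put $b_\zeta = t^{-1}\Arg(\zeta u) \in A$. Then $\|b_\zeta\| \leq \pi/t$ and
$$t \, \partial b_\zeta = \Arg(\zeta z) - \Arg(\zeta z').$$
At a given point of $E_1$, the right hand side equals $\vartheta$ unless the short arc from $\zeta z'$ to $\zeta z$ contains $-1$. This happens for a set of $\zeta$ of normalized Haar measure $|\vartheta|/2\pi \leq t\delta/\pi$.

By Fubini's theorem, there are $\zeta \in \T$ and $E' \subset E_1$ with $\mu(E_1 \setminus E') \leq t\delta/\pi$ such that $\partial b_\zeta = K_0 + r$ on $E'$. Then $b = b_\zeta$ has the required properties.
\end{proof}

\begin{prop}\label{prop:WvN}
For every $0 < \varepsilon < 1$, there is $a = a^* \in A$ such that $H - \partial a$ takes its values in $\Lambda^\perp$ outside a set of measure at most $\varepsilon$.
\end{prop}

\begin{proof}
For $n \geq 1$, choose $t_n \in \Lambda$ with $t_n \geq 2^n$ and put $\delta_n = 2^{-n-1}\varepsilon/t_n$.

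We first find $b_0 = b_0^* \in A$ and $E_1 \subset \Omega$ with $\mu(E_1) \geq 1 - \varepsilon/2$ such that $|H - \partial b_0|_\Lambda \leq \delta_1$ on $E_1$. If $\Lambda = T\Z$, it suffices to approximate $e^{\ri T H}$ in measure by $uJuJ$ and to write $u = e^{\ri T b_0}$. If $\Lambda = \R$, choose $\delta_0 > 0$ with $\mu(|H| > \delta_0) \leq \varepsilon/4$, and apply Lemma \ref{lem:cut} to $K = H$ and $E = \{|H| \leq \delta_0\}$ with $t = \varepsilon/(4\delta_0)$, $\delta = \delta_0$ and $\delta' = \delta_1$.

Suppose that $b_0, \dots, b_{n - 1}$ and $E_n$ have been chosen so that $K_n = H - \partial(b_0 + \dots + b_{n - 1})$ satisfies $|K_n|_\Lambda \leq \delta_n$ on $E_n$. Lemma \ref{lem:cut}, applied with $t_n$, $\delta_n$ and $\delta_{n + 1}$, gives $b_n = b_n^* \in A$ and $E_{n + 1} \subset E_n$ such that
$$\|b_n\| \leq 2^{-n}\pi, \qquad \mu(E_n \setminus E_{n + 1}) \leq 2^{-n-1}\varepsilon, \qquad |K_{n + 1}|_\Lambda \leq \delta_{n + 1} \ \text{ on } E_{n + 1}.$$
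The series $a = \sum_{n \geq 0} b_n$ converges in norm. The set $\bigcap_n E_n$ has measure at least $1 - \varepsilon$, and on it we have $|H - \partial a|_\Lambda = \lim_n |K_n|_\Lambda = 0$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:filtration}}
All the corrections lie in the same abelian algebra. This allows us to make the approximation increasing by taking tail intersections, as one does for hyperfinite equivalence relations (compare \cite{CFW81}).

For $k \geq 1$, let $a_k \in A$ be given by Proposition \ref{prop:WvN} with $\varepsilon = 2^{-k}$. For $n \geq 1$, put
\begin{align*}
\Omega_n &= \{ H - \partial a_k \in \Lambda^\perp \text{ for all } k \geq n\} \subset \Omega, \\
M_n &= \{ x \in M \mid \sigma_t^\varphi(x) = e^{\ri t a_k}xe^{-\ri t a_k} \text{ for all } t \in \Lambda \text{ and all } k \geq n\}.
\end{align*}
The sets $\Omega_n$ increase and $\mu(\Omega_n) \geq 1 - 2^{1 - n}$.

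\begin{prop}\label{prop:filtration}
The sequence $(M_n)_n$ is a $\varphi$-filtration of $M$, and $A \subset M_n$ and $\Lambda \subset \rT(M_n)$ for all $n$. If $\Lambda = \R$, then every $M_n$ is finite.
\end{prop}

\begin{proof}
The algebra $M_n$ is the fixed point algebra of the automorphisms $\Ad(e^{-\ri t a_k}) \circ \sigma_t^\varphi$, for $t \in \Lambda$ and $k \geq n$. These automorphisms preserve $\varphi$, fix $A$ pointwise and commute with $\sigma^\varphi$. So $(M_n)_n$ is an increasing sequence of $\sigma^\varphi$-invariant subalgebras that contain $A$.

Their canonical implementations are the unitaries $e^{\ri t(H - \partial a_k)}$. By \eqref{eq:mean}, the projection onto $\overline{M_n\xi_\varphi}$ is $1_{\Omega_n}$, which tends to $1$ strongly. Hence the $\varphi$-preserving expectation onto $\bigvee_n M_n$ is the identity, and $\bigvee_n M_n = M$.

The modular group of $\varphi|_{M_n}$ is the restriction of $\sigma^\varphi$. For $t \in \Lambda$, it is implemented by $e^{\ri t a_n} \in M_n$. If $\Lambda = \R$, then $M_n$ lies in the centralizer of the faithful positive functional $\varphi(e^{-a_n} \, \cdot \,)$, so $M_n$ is finite.
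\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filtration}]
Let $(M_n)_n$ be any $\varphi$-filtration, for any faithful state $\varphi$, and let $T \in \bigcap_n \rT(M_n)$. Choose $u_n \in \mathcal U(M_n)$ that implements $\sigma_T^\varphi$ on $M_n$. Then $u_n$ commutes with $\varphi|_{M_n}$, so $u_n \in M_\varphi$. It follows that $u_nJu_nJ$ and $\Delta_\varphi^{\ri T}$ agree on $M_n\xi_\varphi$. Hence $T \in \Ta(M)$.

This proves $(\rm ii) \Rightarrow (\rm i)$ and one implication of the last assertion. The converse implications are Proposition \ref{prop:filtration} with $\Lambda = \R$ and with $\Lambda = T\Z$, the case $T = 0$ being trivial.

$(\rm i) \Rightarrow (\rm iii)$ We prove the density statement at the same time. Let $\Gamma \subset \R$ be a dense subgroup and $\varepsilon > 0$. Take $\Lambda = \R$ and keep the notation $\varphi, A, a_k, \Omega_n, M_n$ introduced above. Recall that $\varphi$ can be chosen arbitrarily close to any given faithful state.

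Put $a_0 = 0$ and $c_k = a_{k + 1} - a_k$ for $k \geq 0$. Choose a Borel function $f_k$ with finitely many values, all in $\Gamma$, such that $\|c_k - f_k(c_k)\| \leq 2^{-k-1}\varepsilon$. Put
$$h = \sum_{k \geq 0}(c_k - f_k(c_k)) \in A \quad \text{and} \quad \rho = \frac{\varphi(e^{-h} \, \cdot \,)}{\varphi(e^{-h})}.$$
Then $\|h\| \leq \varepsilon$ and $\log \Delta_\rho = H - \partial h$.

On $\Omega_n$, we have $H = \partial a_n = \sum_{k < n}\partial c_k$. For $k \geq n$, we also have $c_k = Jc_kJ$ on $\Omega_n$, and so $\partial f_k(c_k) = 0$ there. Therefore
$$H - \partial h = \sum_{k < n}\partial f_k(c_k) \quad \text{on } \Omega_n.$$
The right hand side takes finitely many values, all in $\Gamma$. Since $\bigcup_n \Omega_n$ is conull, $\rho$ is $\Gamma$-almost periodic. Since $h \in M_n$ for all $n$, the sequence $(M_n)_n$ is also a $\rho$-filtration. Finally, $\|\rho - \varphi\| \leq e^{2\varepsilon} - 1$.

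$(\rm iii) \Rightarrow (\rm i)$ Put $\Gamma_1 = \Q$ and $\Gamma_2 = \sqrt 2 \, \Q$, and let $\rho_j$ be a $\Gamma_j$-almost periodic faithful state for $j = 1, 2$. Since $\Gamma_1 \cap \Gamma_2 = \{0\}$, the image of $\R$ in the compact metrizable group $\widehat \Gamma_1 \times \widehat \Gamma_2$ is dense. Given $t \in \R$, we can thus find $t_n \in \R$ such that $e^{\ri \gamma t_n} \to e^{\ri \gamma t}$ for $\gamma \in \Gamma_1$ and $e^{\ri \gamma t_n} \to 1$ for $\gamma \in \Gamma_2$. The automorphisms $\sigma_{t_n}^{\rho_1} \circ \sigma_{-t_n}^{\rho_2}$ are inner by Connes' cocycle theorem, and they converge to $\sigma_t^{\rho_1}$.
\end{proof}

\section{The type of a factor up to tensoring with $R_\infty$}

We use the model $(Q, \psi)$ of Subsection \ref{subsec:model}. The Rohlin property was applied to type $\III_1$ factors in \cite{MT12} through the dual flow on the core. Here we apply it to the flow $\sigma^\psi \otimes \id$ on $Q \ovt Q$.

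\begin{lem}\label{lem:Rohlin}
For every $p \in \R$, there are a centralizing sequence of unitaries $(w_n)_n$ in $Q \ovt Q$ and real numbers $p_n \to p$ such that $(\sigma_t^\psi \otimes \id)(w_n) = e^{\ri p_n t}w_n$ for all $t$ and all $n$.
\end{lem}

\begin{proof}
For $\gamma \in \Gamma_0$, put
$$X_\gamma = \{ x \in Q \ovt Q \mid (\sigma_s^\psi \otimes \sigma_t^\psi)(x) = e^{\ri \gamma(s - t)}x \text{ for all } s, t \in \R\}.$$
This space is nonzero, as it contains $v \otimes v^*$ for all $v \in Q(\gamma)$. It lies in the centralizer of $\psi \otimes \psi$ and is stable under polar decomposition. It is a bimodule over the factor $X_0 = Q_\psi \ovt Q_\psi$, which contains $X_\gamma^*X_\gamma$ and $X_\gamma X_\gamma^*$.

Let $w \in X_\gamma$ be a maximal partial isometry. The projections $e = 1 - w^*w$ and $f = 1 - ww^*$ of $X_0$ have the same value under $\psi \otimes \psi$. If they were nonzero, factoriality of $X_0$ would give $fX_\gamma e \neq \{0\}$, contradicting maximality. So $w$ is a unitary.

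Now choose $p_n \in \Gamma_0$ with $p_n \to p$. Let $w_n$ be the image of a unitary of $X_{p_n}$ under the shift by $n$ places on both copies of $Q$. Then $w_n \in X_{p_n}$, and $w_n$ commutes with $\psi \otimes \psi$ and with the first $n$ tensor factors of both copies. The functionals $x(\psi \otimes \psi)$, with $x$ supported on finitely many tensor factors, are norm dense in $(Q \ovt Q)_*$. Hence $(w_n)_n$ is centralizing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Put $T = -2\pi/\log\lambda$. Let $\Lambda = \R$ in case $(\rm i)$ and $\Lambda = T\Z$ in case $(\rm ii)$. Fix a faithful state $\varphi$ on $M$.

Assume first that $M \ovt Q \cong N \ovt Q$, with $N$ of the stated type. Then $\Lambda \subset \rT(N)$. Since $\Ta(Q) = \R$, we get $\Lambda \subset \Ta(N \ovt Q) = \Ta(M \ovt Q)$. For $t \in \Lambda$, the automorphism
$$\sigma_t^\varphi \otimes \id = \sigma_t^{\varphi \otimes \psi} \circ (\id \otimes \sigma_{-t}^\psi)$$
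is therefore approximately inner, hence weakly inner. Testing this on elements of $M \otimes 1$ shows that $t \in \Tw(M)$.

Conversely, assume that $\Lambda \subset \Tw(M)$. On the McDuff factor $P = M \ovt Q \ovt Q$, consider the flows
$$\alpha_t = \sigma_t^\varphi \otimes \sigma_t^\psi \otimes \id \quad \text{and} \quad \beta_t = \id \otimes \sigma_t^\psi \otimes \id.$$
Every $\beta_t$ is approximately inner. By Theorem \ref{thm:Marrakchi}, so is $\alpha_t$ for $t \in \Lambda$.

The sequences $(1 \otimes w_n)_n$ given by Lemma \ref{lem:Rohlin} are centralizing in $P$ and satisfy \eqref{eq:Rohlin} for both flows. So $\alpha$ and $\beta$ have the Rohlin property. Taking $p$ with $pt \notin 2\pi\Z$, we also see that $\alpha_t$ and $\beta_t$ are not centrally trivial for $t \neq 0$. By Theorem \ref{thm:classification}, the restrictions of $\alpha$ and $\beta$ to $\Lambda$ are cocycle conjugate. Their crossed products are thus isomorphic:
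\begin{equation}\label{eq:crossed}
\big( (M \ovt Q) \rtimes_{\sigma^{\varphi \otimes \psi}} \Lambda \big) \ovt Q \; \cong \; M \ovt (Q \rtimes_{\sigma^\psi} \Lambda) \ovt Q.
\end{equation}

The crossed product of a type $\III_1$ factor by the modular action of $\Lambda$ is a factor. It is of type $\II_\infty$ if $\Lambda = \R$ and of type $\III_\lambda$ if $\Lambda = T\Z$ (see \cite[Chapter XII]{Ta03} and \cite[Lemma 1]{Co85}). In particular, $(Q \rtimes \Lambda) \ovt Q$ is an amenable type $\III_1$ factor, so it is isomorphic to $R_\infty$ by \cite{Co85, Ha85}.

Hence \eqref{eq:crossed} reads $N \ovt R_\infty \cong M \ovt R_\infty$ with $N = (M \ovt Q) \rtimes \Lambda$. This proves $(\rm ii)$. For $(\rm i)$, we replace the type $\II_\infty$ factor $N$ by a finite corner, which does not change $N \ovt R_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:core}]
Recall that $\core(R_\infty)$ is the hyperfinite type $\II_\infty$ factor $R_{0, 1}$ and that $R_{0, 1} \ovt R_\infty \cong R_\infty$. For every semifinite factor $N$, we have $\core(N \ovt R_\infty) \cong N \ovt R_{0, 1}$.

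If $M \in \mathcal C$, Theorem \ref{thm:stable} gives $M \cong N \ovt R_\infty$ with $N$ of type $\II_1$. So $\core(M) \cong N \ovt R_{0, 1}$ is McDuff and $\core(M) \ovt R_\infty \cong M$. Conversely, if $N$ is a McDuff type $\II_\infty$ factor, then $N \ovt R_\infty$ belongs to $\mathcal C$ and its core is $N \ovt R_{0, 1} \cong N$.
\end{proof}

\section{Connes' conjecture for modular automorphisms}

The example is a twisted tensor product of $Q$ with a factor $P$, in which the elements of $Q(\gamma)$ act on $P$ by the modular automorphism at time $\gamma$. In this algebra, the modular flow of $P$ is implemented asymptotically, but only by operators that rescale the state.

Let $(P, \varphi) = (\rL(\F_2), \tau) \ast (P_0, \varphi_0)$, where $(P_0, \varphi_0)$ is the free Araki--Woods factor of the regular representation of $\R$ with its free quasi-free state \cite{Sh96}. We need two properties of $P$.

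Firstly, $\rL(\F_2) \subset P_\varphi$, and the conjugation representation of $\F_2$ on $\rL^2(P) \ominus \C\xi_\varphi$ has no almost invariant vectors. Indeed, it is the sum of the conjugation representation on $\ell^2(\F_2 \setminus \{e\})$, whose stabilizers are cyclic, and of a multiple of the regular representation.

Secondly, there is a nonzero $y \in P_0$ such that $\varphi(y^*\sigma_t^\varphi(y)) \to 0$ as $|t| \to \infty$. Such an element is not fixed by any $\sigma_t^\varphi$ with $t \neq 0$. Hence
\begin{equation}\label{eq:mixing}
\inf_{|t| \geq \delta}\|\sigma_t^\varphi(y) - y\|_\varphi > 0 \quad \text{for every } \delta > 0.
\end{equation}

Regard $\Gamma_0$ as a discrete group and form $\widetilde P = P \rtimes_{\sigma^\varphi} \Gamma_0$, with canonical unitaries $(u_\gamma)_\gamma$ and dual state $\widetilde \varphi$. The modular group of $\widetilde\varphi$ extends $\sigma^\varphi$ and fixes every $u_\gamma$. Inside $\widetilde P \ovt Q$, identify $P$ with $P \otimes 1$ and put
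$$\widetilde Q = \{u_\gamma \otimes v \mid \gamma \in \Gamma_0, \ v \in Q(\gamma)\}'' \quad \text{and} \quad M = P \vee \widetilde Q.$$
Both algebras are globally invariant under the flows $\alpha_t = \sigma_t^{\widetilde\varphi} \otimes \id$ and $\beta_t = \id \otimes \sigma_t^\psi$. We regard $\alpha$ and $\beta$ as flows on $M$. Let $\chi$ be the restriction of $\widetilde\varphi \otimes \psi$ to $M$ and put $\xi = \xi_\chi$. Then $\sigma_t^\chi = \alpha_t \circ \beta_t$, and there is a $\chi$-preserving expectation $\rE : M \to \widetilde Q$.

The elements $xu_\gamma \otimes v$, with $x \in P$ and $v \in Q(\gamma)$, span a weakly dense $*$-subalgebra of $M$. This remains true if we only allow $v$ supported on finitely many tensor factors. Comparing inner products, we obtain a unitary identification
\begin{equation}\label{eq:identification}
\rL^2(M) \to \rL^2(P) \otimes \rL^2(Q) : (xu_\gamma \otimes v)\xi \mapsto x\xi_\varphi \otimes v\xi_\psi.
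\end{equation}
It carries $\rL^2(\widetilde Q)$ onto $\xi_\varphi \otimes \rL^2(Q)$. Since $\rL(\F_2)$ commutes with $\widetilde Q$, conjugation by $\F_2$ acts only on the first leg. So if $g_1, g_2 \in \rL(\F_2)$ are the free generators, there is $\kappa > 0$ such that
\begin{equation}\label{eq:gap}
\|x - \rE(x)\|_\chi^2 \leq \kappa \sum_{j = 1}^2 \|g_j x - x g_j\|_\chi^2 \quad \text{for all } x \in M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We proceed in three steps.

\begin{claim}
$M$ is a type $\III_1$ factor.
\end{claim}

The centralizer $M_\chi$ contains $\rL(\F_2)$ and $1 \otimes Q_\psi$. Let $x \in (M_\chi)' \cap M$. By \eqref{eq:gap}, we have $x\xi = \xi_\varphi \otimes \eta$ for some $\eta \in \rL^2(Q)$. This vector $\eta$ is invariant under conjugation by $\mathcal U(Q_\psi)$, so $\eta \in \C\xi_\psi$ by \eqref{eq:mean}. Thus $(M_\chi)' \cap M = \C1$, and $M$ and $M_\chi$ are factors. By \cite[Corollaire 3.2.7]{Co72}, Connes' invariant $\mathrm S(M)$ equals the spectrum of $\Delta_\chi$. It contains $\exp(\Gamma_0)$, so it is $[0, \infty)$.

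\begin{claim}\label{claim:weak}
We have $\Tw(M) = \R$.
\end{claim}

The unitaries $1 \otimes (d^{\otimes n})^{\ri t}$ lie in $M_\chi$. They implement $\beta_t$ on $xu_\gamma \otimes v$ whenever $v$ is supported on the first $n$ tensor factors. So $\beta_t \in \AInn(M)$ for all $t$.

Consider the partial isometries $v_n = u_1 \otimes e_{12}^{(n)} \in M$. They are eigenoperators of $\sigma^\chi$ with a common eigenvalue, and $\chi(v_n^*v_n) > 0$ does not depend on $n$. So they define a nonzero partial isometry $V \in M^\omega$. We have $v_nx = \alpha_1(x)v_n$ for $x \in P$. The same relation holds for $x = u_\gamma \otimes v$ and $n$ large, if $v$ is supported on finitely many tensor factors. By weak continuity, $Vx = \alpha_1(x)V$ for all $x \in M$.

Proposition \ref{prop:AHHM} shows that $\alpha_1$ is weakly inner. Using $u_{\sqrt 2} \otimes e_{13}^{(n)}$, we see that $\alpha_{\sqrt 2}$ is weakly inner as well. Hence the closed group $\Tw(M)$ contains $\Gamma_0$, which is dense in $\R$.

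\begin{claim}\label{claim:proper}
If $w_n \in \mathcal U(M)$ and $t_n \in \R$ satisfy $\Ad(w_n) \circ \sigma_{t_n}^\chi \to \id$, then $t_n \to 0$.
\end{claim}

Since $\beta_{t_n} \in \AInn(M)$, we may change the unitaries $w_n$ and assume that $\alpha_{t_n} \circ \Ad(w_n) \to \id$. As $\alpha$ preserves $\chi$, this gives
$$\|w_n\xi - \xi w_n\| \to 0 \quad \text{and} \quad \|w_nxw_n^* - \sigma_{-t_n}^\varphi(x)\|_\chi \to 0 \quad \text{for all } x \in P.$$
Combining the two limits, we obtain
\begin{equation}\label{eq:intertwine}
\|w_n x \xi - \sigma_{-t_n}^\varphi(x)w_n\xi\| \to 0 \quad \text{for all } x \in P.
\end{equation}

Put $z_n = \rE(w_n)$. Applying \eqref{eq:intertwine} to $g_1$ and $g_2$ and using \eqref{eq:gap}, we get $\|w_n - z_n\|_\chi \to 0$. The sequence $(w_n - z_n)_n$ is bounded, so it tends to $0$ strongly. Hence \eqref{eq:intertwine} also holds with $z_n$ in place of $w_n$.

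Using \eqref{eq:identification}, write $z_n\xi = \sum_\gamma \xi_\varphi \otimes \eta_{n, \gamma}$ with $\eta_{n, \gamma} \in \overline{Q(\gamma)\xi_\psi}$. Then
$$z_n y \xi = \sum_\gamma \sigma_\gamma^\varphi(y)\xi_\varphi \otimes \eta_{n, \gamma}.$$
Indeed, this formula is clear for finite sums of elements $u_\gamma \otimes v$, and it extends to $\widetilde Q$ by strong density. Put $\mu_n = \sum_\gamma \|\eta_{n, \gamma}\|^2\delta_\gamma$. Then \eqref{eq:intertwine} for $x = y$ becomes
\begin{equation}\label{eq:integral}
\int_\R \|\sigma_{\gamma + t_n}^\varphi(y) - y\|_\varphi^2 \, \mathrm d\mu_n(\gamma) \to 0.
\end{equation}

On the other hand, $w_n^*\chi w_n \to \chi$ in norm, so \eqref{eq:continuity} gives $w_n^*\sigma_s^\chi(w_n) \to 1$ strongly for all $s \in \R$. Therefore
$$\int_\R e^{\ri \gamma s} \, \mathrm d\mu_n(\gamma) = \langle \Delta_\chi^{\ri s}z_n\xi, z_n\xi \rangle \to 1 \quad \text{for all } s \in \R.$$
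By L\'evy's continuity theorem, $\mu_n([-\delta, \delta]) \to 1$ for every $\delta > 0$. Together with \eqref{eq:mixing} and \eqref{eq:integral}, this forces $|t_n| < 2\delta$ for $n$ large. This proves Claim \ref{claim:proper}.

\smallskip

We can now conclude. Claim \ref{claim:proper}, applied to a constant sequence $(t_n)_n$, gives $\Ta(M) = \{0\}$. If $\rho$ were an almost periodic faithful state on $M$, there would be $t_n \to \infty$ with $\sigma_{t_n}^\rho \to \id$. Since $\sigma_{t_n}^\rho = \Ad([\mathrm D\rho : \mathrm D\chi]_{t_n}) \circ \sigma_{t_n}^\chi$, this would contradict Claim \ref{claim:proper}. The last assertion of the theorem follows from Claim \ref{claim:weak} and Theorem \ref{thm:stable}.
\end{proof}

\begin{thebibliography}{AHHM18}

\bibitem[AH12]{AH12} H.\ Ando, U.\ Haagerup, \textit{Ultraproducts of von Neumann algebras.} J.\ Funct.\ Anal.\ \textbf{266} (2014), 6842--6913.

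\bibitem[AHHM18]{AHHM18} H.\ Ando, U.\ Haagerup, C.\ Houdayer, A.\ Marrakchi, \textit{Structure of bicentralizer algebras and inclusions of type $\III$ factors.} Math.\ Ann.\ \textbf{376} (2020), 1145--1194.

\bibitem[AW68]{AW68} H.\ Araki, E.J.\ Woods, \textit{A classification of factors.} Publ.\ Res.\ Inst.\ Math.\ Sci.\ Ser.\ A \textbf{4} (1968), 51--130.

\bibitem[Co72]{Co72} A.\ Connes, \textit{Une classification des facteurs de type $\III$.} Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{6} (1973), 133--252.

\bibitem[Co74]{Co74} A.\ Connes, \textit{Almost periodic states and factors of type $\III_1$.} J.\ Funct.\ Anal.\ \textbf{16} (1974), 415--445.

\bibitem[Co75a]{Co75a} A.\ Connes, \textit{Outer conjugacy classes of automorphisms of factors.} Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{8} (1975), 383--419.

\bibitem[Co75b]{Co75b} A.\ Connes, \textit{Classification of injective factors.} Ann.\ of Math.\ \textbf{104} (1976), 73--115.

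\bibitem[Co85]{Co85} A.\ Connes, \textit{Factors of type $\III_1$, property $L'_\lambda$ and closure of inner automorphisms.} J.\ Operator Theory \textbf{14} (1985), 189--211.

\bibitem[CFW81]{CFW81} A.\ Connes, J.\ Feldman, B.\ Weiss, \textit{An amenable equivalence relation is generated by a single transformation.} Ergodic Theory Dynam.\ Systems \textbf{1} (1981), 431--450.

\bibitem[Ha73]{Ha73} U.\ Haagerup, \textit{The standard form of von Neumann algebras.} Math.\ Scand.\ \textbf{37} (1975), 271--283.

\bibitem[Ha85]{Ha85} U.\ Haagerup, \textit{Connes' bicentralizer problem and uniqueness of the injective factor of type $\III_1$.} Acta Math.\ \textbf{158} (1987), 95--148.

\bibitem[HJX10]{HJX10} U.\ Haagerup, M.\ Junge, Q.\ Xu, \textit{A reduction method for noncommutative $L_p$-spaces and applications.} Trans.\ Amer.\ Math.\ Soc.\ \textbf{362} (2010), 2125--2165.

\bibitem[HM26]{HM26} C.\ Houdayer, A.\ Marrakchi, \textit{The classification of flows on $\II_1$ factors and Connes' bicentralizer problem.} arXiv:2609.11462.

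\bibitem[Ma18]{Ma18} A.\ Marrakchi, \textit{Full factors, bicentralizer flow and approximately inner automorphisms.} Invent.\ Math.\ \textbf{222} (2020), 375--398.

\bibitem[Ma23]{Ma23} A.\ Marrakchi, \textit{Kadison's problem for type $\III$ subfactors and the bicentralizer conjecture.} Invent.\ Math.\ \textbf{239} (2025).

\bibitem[Ma24]{Ma24} A.\ Marrakchi, \textit{Almost almost periodic type $\III_1$ factors and their $3$-cohomology obstructions.} Preprint, 2024.

\bibitem[Ma26]{Ma26} A.\ Marrakchi, \textit{Kadison's problem and ergodicity of the bicentralizer flow.} arXiv:2606.23636.

\bibitem[MT12]{MT12} T.\ Masuda, R.\ Tomatsu, \textit{Rohlin flows on von Neumann algebras.} Mem.\ Amer.\ Math.\ Soc.\ \textbf{244} (2016), no.\ 1153.

\bibitem[Op26]{Op26} OpenAI, \textit{Expected amenable subalgebras preserving core commutants.} Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Po81]{Po81} S.\ Popa, \textit{On a problem of R.V.\ Kadison on maximal abelian $*$-subalgebras in factors.} Invent.\ Math.\ \textbf{65} (1981), 269--281.

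\bibitem[Sh96]{Sh96} D.\ Shlyakhtenko, \textit{Free quasi-free states.} Pacific J.\ Math.\ \textbf{177} (1997), 329--368.

\bibitem[Ta71]{Ta71} M.\ Takesaki, \textit{Conditional expectations in von Neumann algebras.} J.\ Funct.\ Anal.\ \textbf{9} (1972), 306--321.

\bibitem[Ta03]{Ta03} M.\ Takesaki, \textit{Theory of operator algebras $\II$.} Encyclopaedia Math.\ Sci.\ \textbf{125}, Springer, Berlin, 2003.

\bibitem[Zh26]{Zh26} S.\ Zhou, \textit{A Poisson boundary solution to Connes' bicentralizer conjecture and Kadison's problem on MASA.} arXiv:2611.24787.

\end{thebibliography}

\end{document}
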